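\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\su}{\sum\nolimits'_u}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{On influential coordinates of quantum Boolean functions:\\
the quantum KKL conjecture on all alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a projective measurement with two equally likely outcomes is
applied to $n$ maximally mixed qubits. How small can the influences of all
the qubits be? The Poincar\'e inequality shows that one of them is at least
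$1/n$. If the measurement is diagonal, that is, an ordinary Boolean
function, the theorem of Kahn, Kalai and Linial improves this to order
$(\ln n)/n$. Montanaro and Osborne conjectured in 2008 that the same bound
holds for every measurement. Later work established versions in which the
influences are replaced by larger quantities.

We prove the conjecture, and we determine how the answer depends on the
size of the alphabet. If $A$ is a Hermitian unitary on $n$ systems of
dimension $d$, then some system has influence at least
$c \Var(A)\,(1+\ln n/\ln d)/n$, where $c>0$ is an absolute constant. This
is optimal in both $n$ and $d$. We also show that Talagrand's strengthening
of the classical theorem is \emph{false} for quantum Boolean functions.
The main step is to show, using the hypercontractive inequality on an
alphabet of size $d^2$, that an operator with small influences almost
commutes with its own smoothed derivatives.
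\end{abstract}

\section{Introduction}

Fix integers $d \ge 2$ and $n \ge 1$, and let $\cM$ be the algebra of
operators on $(\C^d)^{\otimes n}$. We refer to the tensor factors as
\emph{sites}. Write $\tau$ for the trace on $\cM$, normalized by
$\tau(1)=1$, and put $\langle X,Y\rangle=\tau(X^*Y)$ and
$\|X\|_p=\tau(|X|^p)^{1/p}$. An operator $A \in \cM$ is \emph{Boolean} if
$A=A^*$ and $A^2=1$. Boolean operators describe projective measurements
with two outcomes, and the diagonal ones are the functions
$[d]^n \to \{-1,1\}$.

Let $E_i$ be the map which takes the normalized partial trace over site
$i$ and puts the identity in its place. The \emph{influence} of site $i$,
the \emph{total influence} and the \emph{variance} are
\[
  \Inf_i(A)=\|A-E_iA\|_2^2, \qquad
  I(A)=\sum_{i=1}^n \Inf_i(A), \qquad
  \Var(A)=\|A-\tau(A)\|_2^2 .
\]
The Poincar\'e inequality $\Var(A)\le I(A)$ provides a site with influence
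at least $\Var(A)/n$. The quantum KKL problem asks whether, for Boolean
$A$, this bound can be improved by a factor of order $\ln n$.

\subsection{Motivation and Related Work}

For functions on $\{0,1\}^n$ the improvement is the theorem of Kahn, Kalai
and Linial~\cite{KKL}. It answered a question about collective coin
flipping, and it is sharp for the tribes function of Ben-Or and
Linial~\cite{BL}. It was extended to other product spaces in~\cite{BKKKL},
and Talagrand~\cite{Talagrand} strengthened it to
\begin{equation}\label{eq:talagrand}
  \Var(f) \le C \sum_{i=1}^n \frac{\Inf_i(f)}{\ln (e/\Inf_i(f))},
  \qquad f:\{0,1\}^n\to\{-1,1\}.
\end{equation}
See~\cite{ODonnell} for the many applications of these results.

Montanaro and Osborne~\cite{MO} introduced quantum Boolean functions, and
conjectured that every Boolean $A$ on $n$ qubits with $\tau(A)=0$ has a
qubit of influence $\Omega((\ln n)/n)$. They proved a hypercontractive
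inequality for operators and confirmed the conjecture in special cases.
Rouz\'e, Wirth and Zhang~\cite{RWZ} obtained analogues of the theorems of
KKL, Talagrand and Friedgut for the $L_1$ influences $\|A-E_iA\|_1$.
Further inequalities of this kind appear in~\cite{BGX,JLLZ,ChangLi}, and
the results of~\cite{RWZ} were recently extended to every $d$ by Dong,
Gao, Ou, Yao and Zhou~\cite{DGOYZ}. These results do not imply the
conjecture, because an $L_1$ influence can be as large as the square root
of the influence. We know of no earlier bound, valid for all Boolean
operators, that improves on $\Var(A)/n$ by an unbounded factor.

The difficulty can be seen in one example. A derivative of a classical
Boolean function takes only the values $0$ and $\pm1$. If its norm is
small then it is supported on a small set, and hypercontractivity shows
that small sets are sensitive to noise. Now let $X$ and $Z$ be Pauli
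matrices on one qubit, and consider the Boolean operator
\begin{equation}\label{eq:rotation}
  A=\cos(\theta)\,Z+\sin(\theta)\,X, \qquad
  \theta=\frac{z_1+\dots+z_N}{\sqrt N},
\end{equation}
which is controlled by $N$ further qubits with values $z_j=\pm1$. Its
derivative in $z_j$ has size about $N^{-1/2}$ everywhere, and it is stable
under noise.

Our treatment of large alphabets draws on the work of Chan, Mossel and
Neeman~\cite{CMN} on
extracting common randomness over an alphabet of size $s$. Following
Bogdanov and Mossel~\cite{BM}, they bound the noise stability of a small
set by hypercontractivity. By using the sharp inequality of
Oleszkiewicz~\cite{Oleszkiewicz}, they show that the gain in the exponent
is of order $1/\ln s$ and that subcubes are nearly extremal. We apply the
same inequality with $s=d^2$, the letters being the Weyl operators on one
site. The scale $1/\ln s$ turns out to be the correct one for our problem
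as well, and unions of subcubes are again nearly extremal.

\subsection{Our results}

We prove the conjecture of Montanaro and Osborne. More generally, we show
that a Boolean operator whose influences are all at most $\delta$ has
total influence at least $c\Var(A)\ln(1/\delta)/\ln d$. This determines
the smallest possible value of the largest influence of a Boolean operator
with variance bounded below, up to a constant factor, for all $n$ and $d$.

The proof rests on two observations. First, the relation $A^2=1$ forces a
derivative of $A$ that is small everywhere to almost \emph{anticommute}
with $A$. Second, if all the influences of $A$ are small, then the
noise-stable part of a derivative almost \emph{commutes} with $A$. Hence
that part must be small. Example~\eqref{eq:rotation} escapes the argument
only because it contains a qubit of large influence.

The second observation is related to the fact that fluctuation observables
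commute in the limit in a tracial state~\cite{GVV}, and to the invariance
principle of Qin and Yao~\cite{QY}. We need an estimate that remains
useful up to degree $\ln(1/\delta)/\ln d$, and we prove one directly. The
semigroup framework follows~\cite{CEL,RWZ}.

We then show that~\eqref{eq:talagrand} fails for Boolean operators, so the
quantum theorem cannot be deduced from it as the classical one can. We do
not know whether the theorem of Benjamini, Kalai and Schramm~\cite{BKS}
survives: must a sequence of Boolean operators on qubits with
$\sum_i \Inf_i(A)^2\to0$ be noise sensitive?

\section{Definitions and results}

Throughout, $s=d^2$, and $c$ and $C$ denote positive absolute constants
whose values may change from line to line.

For $b=(x,y)\in\Z_d^2$, the Weyl operator $w_b$ is the unitary on $\C^d$
that maps the $j$th basis vector to $e^{2\pi i yj/d}$ times the $(j+x)$th.
The product $w_aw_b$ is a multiple of $w_{a+b}$ by a number of modulus
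one. Moreover $w_bw_aw_b^*=\chi_a(b)w_a$, where $\chi_a$ is a character of
$\Z_d^2$ that is trivial only for $a=0$. The operators
$W_a=w_{a_1}\otimes\dots\otimes w_{a_n}$, for $a\in(\Z_d^2)^n$, form an
orthonormal basis of $\cM$, and we write $X=\sum_a \widehat X(a)W_a$. The
map $E_i$ fixes $W_a$ if $a_i=0$ and annihilates it otherwise, so
\[
  \Inf_i(X)=\sum_{a:\,a_i\ne0}|\widehat X(a)|^2 .
\]
Let $|a|=\#\{i:a_i\neq0\}$. For real $k\ge0$, let $X^{\le k}$ be the part
of the expansion with $|a|\le k$, and let $X^{>k}=X-X^{\le k}$. We say
that $X$ has \emph{degree at most $k$} if $X^{>k}=0$.

Put $L=\sum_i(\Id-E_i)$, so that $LW_a=|a|W_a$. The noise operator
\[
  T_t=e^{-tL}=\prod_{i=1}^n\big(e^{-t}\Id+(1-e^{-t})E_i\big), \qquad t \ge 0,
\]
is unital and completely positive.

Finally, for a pair $u=(i,b)$ with $1\le i\le n$ and $b\in\Z_d^2$, let
$U_u$ act as $w_b$ on site $i$ and as the identity elsewhere. Define
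\[
  \partial_uX=\frac{X-U_uXU_u^*}{2}, \qquad
  \su=\frac1s\sum_{i=1}^n\sum_{b\in\Z_d^2}.
\]
The derivative $\partial_u$ maps Hermitian operators to Hermitian
operators. Since $\partial_uW_a=\frac12(1-\chi_{a_i}(b))W_a$, it commutes
with $T_t$. The same formula shows that $E_iX$ is the average of
$U_uXU_u^*$ over $b$, and that
\begin{equation}\label{eq:dirichlet}
  \|\partial_uX\|_2^2\le\Inf_i(X), \qquad
  \su\langle\partial_uX,\partial_uY\rangle=\frac12\langle X,LY\rangle .
\end{equation}
In particular, $\su\|\partial_uX\|_2^2=I(X)/2$.

\subsection{Reduction to a question about commutators}

For a Boolean operator $A$ and $t>0$, define
\[
  J(t)=\langle A,LT_tA\rangle=\sum_a|a|\,e^{-t|a|}|\widehat A(a)|^2,
  \qquad
  R(t)=\Big(\su\big\|[\partial_uT_tA,A]\big\|_2^2\Big)^{1/2},
\]
where $[X,Y]=XY-YX$. We have $J(t)\le I(A)$ and
\begin{equation}\label{eq:variance}
  \Var(A)=\int_0^\infty J(t)\,dt,
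\end{equation}
so our task is to show that $J$ decays quickly. The first result says that
the commutators in $R(t)$ are the only obstruction. They vanish when $A$
is diagonal.

\begin{theorem}\label{thm:reduction}
Let $A$ be Boolean, with $\Inf_i(A)\le\delta$ for every $i$. Then for all
$t>0$ and $k\ge0$,
\[
  J(t)\le\Big(e^{-tk}+\delta^{1/4}(3\sqrt s)^{k/2}\Big)I(A)
  +R(t)\sqrt{I(A)} .
\]
\end{theorem}

The second result controls commutators of operators of low degree.

\begin{theorem}\label{thm:commutator}
Let $1\le k\le m$. Suppose that $X$ has degree at most $k$, that $Y$ has
degree at most $m$, and that $\Inf_i(Y)\le\delta$ for every $i$. Then
\[
  \big\|[X,Y]\big\|_2^2\le
  8km\Big(\frac{23s^2m}{k}\Big)^k\delta\,\|X\|_2^2 .
\]
\end{theorem}

It will be important that only the smaller of the two degrees appears in
the exponent.

\subsection{Lower bounds on influences}

The following is the main theorem of the paper.

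\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For all
$d\ge2$, $n\ge1$ and $0<\delta\le1$, every Boolean operator $A$ on
$(\C^d)^{\otimes n}$ with $\max_i\Inf_i(A)\le\delta$ satisfies
\[
  I(A)\ge c\,\Var(A)\,\frac{\ln(1/\delta)}{\ln d}.
\]
\end{theorem}

Equivalently, a non-constant Boolean operator has a site of influence at
least $d^{-CI(A)/\Var(A)}$, however large $n$ may be. The conjecture of
Montanaro and Osborne is the case $d=2$, $\Var(A)=1$ of the next
corollary.

\begin{corollary}\label{cor:kkl}
Every Boolean operator $A$ on $(\C^d)^{\otimes n}$ satisfies
\[
  \max_i\Inf_i(A)\ge c\,\frac{\Var(A)}{n}\Big(1+\frac{\ln n}{\ln d}\Big).
\]
\end{corollary}

\begin{proof}
Let $\delta=\max_i\Inf_i(A)$. We may assume that $\delta>0$. Since
$n\delta\ge I(A)\ge\Var(A)$, it is enough to show that
$n\delta\ge c\Var(A)\ln n/\ln d$. If $\delta\ge n^{-1/2}$, this holds
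because $\sqrt n\ge\ln n$ and $\Var(A)\le1$. Otherwise
$\ln(1/\delta)\ge\frac12\ln n$, and it follows from
Theorem~\ref{thm:main}.
\end{proof}

\subsection{Two examples: tribes and a moving qubit}

A version of the tribes function shows that Corollary~\ref{cor:kkl} is
sharp on every alphabet.

\begin{proposition}\label{prop:tribes}
For all $d\ge2$ and $n\ge6$ there is a diagonal Boolean operator $A$ with
$\Var(A)\ge3/4$ and
\[
  \max_i\Inf_i(A)\le\frac8n\Big(1+\frac{\ln n}{\ln d}\Big).
\]
\end{proposition}

Thus quantum and classical Boolean functions obey the same bound on their
largest influence. They behave differently when each influence is weighted
by its own logarithm.

\begin{proposition}\label{prop:moving}
For every $\eta>0$ there is a Boolean operator $A$ on finitely many qubits
with $\Var(A)=1$ and
\[
  \sum_i\frac{\Inf_i(A)}{\ln(e/\Inf_i(A))}\le\eta .
\]
\end{proposition}

Here a term with $\Inf_i(A)=0$ is read as zero. The example elaborates
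on~\eqref{eq:rotation}: as the control parameter changes, the measured
observable moves continuously from one qubit to the next. It does not
contradict the inequalities of Talagrand type in~\cite{MO,RWZ}, which
involve $L_1$ norms of derivatives.

\section{Reduction to commutators}

We begin with the hypercontractive inequality. Give $(\Z_d^2)^n$ the
uniform measure, and let $N_\rho$ be the classical noise operator, which
keeps each coordinate with probability $\rho$ and resamples it otherwise.
The characters $e_a(z)=\prod_i\chi_{a_i}(z_i)$ are orthonormal, and they
satisfy $e_ae_b=e_{a+b}$ and $N_\rho e_a=\rho^{|a|}e_a$. A function has
degree at most $k$ if it lies in the span of the $e_a$ with $|a|\le k$. We
use the following theorem of Oleszkiewicz~\cite{Oleszkiewicz}, in the form
for product spaces that appears in~\cite{CMN}; see also~\cite{Wolff}.

\begin{theorem}\label{thm:hyper}
Let $1<p<2$, $\alpha=1/s$ and $\beta=1-\alpha$. If $\rho\ge0$ and
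\[
  \rho^2\le
  \frac{\beta^{2-2/p}-\alpha^{2-2/p}}{\alpha^{1-2/p}\beta-\beta^{1-2/p}\alpha},
\]
then $\|N_\rho f\|_2\le\|f\|_p$ for every real function $f$ on
$(\Z_d^2)^n$.
\end{theorem}

The conclusion extends to complex $f$, because
$|N_\rho f|\le N_\rho|f|$. The consequences below are standard
(see~\cite[Chapter~10]{ODonnell} for the first), but we include the short
proofs.

\begin{lemma}\label{lem:degree}
If $q>2$ and $f:(\Z_d^2)^n\to\C$ has degree at most $k$, then
\begin{equation}\label{eq:classical-degree}
  \|f\|_q^2\le\big((q-1)s^{1-2/q}\big)^k\|f\|_2^2 .
\end{equation}
If $X\in\cM$ has degree at most $k$, then
$\|X\|_4\le(3\sqrt s)^{k/2}\|X\|_2$.
\end{lemma}

\begin{proof}
Let $p$ be the exponent conjugate to $q$, and put $\theta=1-2/q=2/p-1$.
The threshold for $\rho^2$ in Theorem~\ref{thm:hyper} equals
\[
  (s-1)^{-\theta}\,
  \frac{1-(s-1)^{-(1-\theta)}}{1-(s-1)^{-(1+\theta)}}
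  \ \ge\ s^{-\theta}\,\frac{1-\theta}{1+\theta}
  \ =\ \frac{s^{-\theta}}{q-1},
\]
where we used that $x\mapsto1-(s-1)^{-x}$ is concave and vanishes at zero.
Take $\rho^2=s^{-\theta}/(q-1)$. By duality, $N_\rho$ is a contraction from
$L_2$ to $L_q$. Hence
$\|f\|_q\le\|N_\rho^{-1}f\|_2\le\rho^{-k}\|f\|_2$, which
is~\eqref{eq:classical-degree}.

For the second claim, let $f=\sum_a|\widehat X(a)|e_a$. The coefficient of
$W_h$ in $X^*X$ has modulus at most
$\sum_{b-a=h}|\widehat X(a)||\widehat X(b)|$, which is the coefficient of
$e_h$ in $|f|^2$. Therefore $\|X\|_4^2=\|X^*X\|_2\le\|f\|_4^2$. Now
apply~\eqref{eq:classical-degree} with $q=4$, noting that
$\|f\|_2=\|X\|_2$.
\end{proof}

A derivative $D$ of a classical Boolean function $A$ satisfies $D=AD^2$.
For operators, this identity holds up to a commutator.

\begin{lemma}\label{lem:identity}
Let $A$ be Boolean and $D=\partial_uA$. Then for every $H\in\cM$,
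\[
  \tau(DH)=\tau(AD^2H)-\frac12\,\tau\big(DA\,[H,A]\big).
\]
\end{lemma}

\begin{proof}
Both $A$ and $A-2D=U_uAU_u^*$ square to the identity, and so
$AD+DA=2D^2$. Multiplying on the left by $A$ gives $D+ADA=2AD^2$. Multiply
this by $H$, take the trace, and use
\[
  \tau(ADAH)=\tau(DA\,HA)=\tau(DH)+\tau\big(DA\,[H,A]\big). \qedhere
\]
\end{proof}

From now on we write
\[
  D_u=\partial_uA, \qquad H_u=\partial_uT_tA=T_tD_u, \qquad
  \xi_u=[H_u,A].
\]
Note that $D_u$ and $H_u$ are Hermitian, that $\|D_u\|_\infty\le1$, and
that
\begin{equation}\label{eq:tails}
  \|H_u^{\le k}\|_2\le\|D_u\|_2, \qquad
  \|H_u^{>k}\|_2\le e^{-tk}\|D_u\|_2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
By~\eqref{eq:dirichlet}, Lemma~\ref{lem:identity} and the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:J-split}
  J(t)=2\su\tau(D_uH_u)
  \le2\su\big|\tau(AD_u^2H_u)\big|+R(t)\sqrt{I(A)/2}.
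\end{equation}
Since $\|D_u\|_\infty\le1$, we have $\|D_u^2\|_2\le\|D_u\|_2$ and
$\|D_u^2\|_{4/3}\le\|D_u\|_2^{3/2}$. H\"older's inequality,
Lemma~\ref{lem:degree} and~\eqref{eq:tails} now give
\begin{align*}
  \big|\tau(AD_u^2H_u)\big|
  &\le\|D_u^2\|_2\|H_u^{>k}\|_2+\|D_u^2\|_{4/3}\|H_u^{\le k}\|_4\\
  &\le e^{-tk}\|D_u\|_2^2+(3\sqrt s)^{k/2}\|D_u\|_2^{5/2}.
\end{align*}
By~\eqref{eq:dirichlet}, $\|D_u\|_2^{1/2}\le\delta^{1/4}$ and
$2\su\|D_u\|_2^2=I(A)$. Substituting into~\eqref{eq:J-split} proves the
theorem.
\end{proof}

\section{An upper bound on commutators}

The idea behind Theorem~\ref{thm:commutator} is that if two Weyl operators
fail to commute, then there is a site at which both of them \emph{and
their product} are non-trivial. The product has few non-trivial sites, so
we can sum over that site at little cost.

\begin{proof}[Proof of Theorem~\ref{thm:commutator}]
Let $f$ and $g$ be functions on $(\Z_d^2)^n$ of degrees at most $k$ and
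$m$. Take $q=2+2m/k$ and $r=2+2k/m$, so that $1/q+1/r=1/2$. By H\"older's
inequality and~\eqref{eq:classical-degree},
\begin{align}
  \|fg\|_2^2
  &\le\Big(1+\frac{2m}{k}\Big)^k\Big(1+\frac{2k}{m}\Big)^m
  s^{2km/(k+m)}\,\|f\|_2^2\|g\|_2^2\notag\\
  &\le\Big(\frac{23s^2m}{k}\Big)^k\|f\|_2^2\|g\|_2^2,
  \label{eq:product}
\end{align}
where we used $1+2m/k\le3m/k$, $(1+2k/m)^m\le e^{2k}$ and $3e^2<23$.

For each site $j$, define
\[
  f_j=\sum_{a:\,a_j\ne0}|\widehat X(a)|\,e_a, \qquad
  g_j=\sum_{b:\,b_j\ne0}|\widehat Y(b)|\,e_b .
\]
Then $\|f_j\|_2^2=\Inf_j(X)$ and $\|g_j\|_2^2=\Inf_j(Y)$. Let
$\gamma_j(h)\ge0$ be the coefficient of $e_h$ in $f_jg_j$.

The commutator $[W_a,W_b]$ is a multiple of $W_{a+b}$ by a number of
modulus at most $2$. If it is not zero, then $w_{a_j}$ and $w_{b_j}$ fail
to commute for some $j$, and for this $j$ none of $a_j$, $b_j$ and
$a_j+b_j$ is zero. It follows that the coefficient of $W_h$ in $[X,Y]$ has
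modulus at most
\[
  2\sum_{j:\,h_j\ne0}\gamma_j(h).
\]
This coefficient vanishes unless $|h|\le k+m\le2m$. By the Cauchy--Schwarz
inequality and~\eqref{eq:product},
\begin{align*}
  \big\|[X,Y]\big\|_2^2
  &\le8m\sum_j\sum_h\gamma_j(h)^2=8m\sum_j\|f_jg_j\|_2^2\\
  &\le8m\Big(\frac{23s^2m}{k}\Big)^k\sum_j\Inf_j(X)\Inf_j(Y).
\end{align*}
The last sum is at most $\delta I(X)\le\delta k\|X\|_2^2$.
\end{proof}

To apply Theorem~\ref{thm:commutator} to $\xi_u=[H_u,A]$, we have to
discard the part of $A$ of high degree. That part is small only in $L_2$,
so we need a bound on the other factors in operator norm. It comes from
the reverse Poincar\'e inequality of Bakry--\'Emery theory~\cite{BGL},
whose matrix version is also used in~\cite{RWZ}.

\begin{lemma}\label{lem:gradient}
If $A$ is Boolean and $t>0$, then
\[
  \su H_u^2\le\frac1{4t}, \qquad
  \su\xi_u^*\xi_u=\su\xi_u\xi_u^*\le\frac1t .
\]
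\end{lemma}

\begin{proof}
For Hermitian $G$, expanding the squares gives
\begin{align*}
  4\su(\partial_uG)^2
  &=\sum_i\big(G^2-G\,E_iG-(E_iG)\,G+E_i(G^2)\big)\\
  &=G\,LG+(LG)\,G-L(G^2).
\end{align*}
Applying this with $G=T_{t-r}A$ for $0\le r\le t$, we find
\[
  \frac{d}{dr}\,T_r\big((T_{t-r}A)^2\big)
  =4\su T_r\big((\partial_uT_{t-r}A)^2\big)\ge4\su H_u^2 .
\]
The last step is Kadison's inequality $T_r(B^2)\ge(T_rB)^2$ for Hermitian
$B$, together with the fact that $T_r$ commutes with $\partial_u$.
Integrating over $r$ gives
$4t\su H_u^2\le T_t(A^2)-(T_tA)^2\le1$.

For the second claim, note that $\xi_u^*=-\xi_u$. The inequality
$(P-Q)^*(P-Q)\le2P^*P+2Q^*Q$, with $P=H_uA$ and $Q=AH_u$, gives
$\xi_u^*\xi_u\le2AH_u^2A+2H_u^2$. Now sum over $u$.
\end{proof}

\begin{proposition}\label{prop:R}
Let $A$ be Boolean, with $\Inf_i(A)\le\delta$ for every $i$. For all $t>0$
and $1\le k\le m$,
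\[
  R(t)\le\Big(2e^{-tk}+\sqrt\kappa+2(tm)^{-1/4}\Big)\sqrt{I(A)},
  \qquad\text{where }
  \kappa=8km\Big(\frac{23s^2m}{k}\Big)^k\delta .
\]
\end{proposition}

\begin{proof}
Write $R=R(t)$ and $I=I(A)$. We have $R^2=\su\langle\xi_u,[H_u,A]\rangle$,
and we split the commutator as
\[
  [H_u,A]=[H_u^{>k},A]+[H_u^{\le k},A^{\le m}]+[H_u^{\le k},A^{>m}].
\]
Since $A$ is unitary, \eqref{eq:tails} shows that the first term has $L_2$
norm at most $2e^{-tk}\|D_u\|_2$. The influences of $A^{\le m}$ are at
most $\delta$, so by Theorem~\ref{thm:commutator} the second term has
$L_2$ norm at most $\sqrt\kappa\,\|D_u\|_2$. By the Cauchy--Schwarz
inequality, these two terms contribute at most
$(2e^{-tk}+\sqrt\kappa)R\sqrt I$ to $R^2$.

For the third term, put $Y=A^{>m}$, so that $\|Y\|_2^2\le I/m$. By
cyclicity of the trace,
\[
  \big\langle\xi_u,[H_u^{\le k},Y]\big\rangle
  =\big\langle\xi_uY^*,H_u^{\le k}\big\rangle
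  -\big\langle Y^*\xi_u,H_u^{\le k}\big\rangle .
\]
Lemma~\ref{lem:gradient} gives
\[
  \su\|\xi_uY^*\|_2^2=\tau\Big(Y\Big(\su\xi_u^*\xi_u\Big)Y^*\Big)
  \le\frac{I}{tm},
\]
and the same bound holds for $\su\|Y^*\xi_u\|_2^2$. Since
$\su\|H_u^{\le k}\|_2^2\le I$, the third term contributes at most
$2I(tm)^{-1/2}$. Altogether,
\[
  R^2\le\big(2e^{-tk}+\sqrt\kappa\big)R\sqrt I+2I(tm)^{-1/2}.
\]
For $x,y\ge0$, the inequality $R^2\le xR+y$ implies $R\le x+\sqrt y$, and
the proposition follows.
\end{proof}

\section{A lower bound on the total influence}

It remains to choose the degrees $k$ and $m$. Write $\delta=s^{-9K}$. We
will show that $J(t)$ begins to decay at time $1/K$. As $t$ grows we may
lower $k$, and this leaves room to raise $m$ far enough that the decay is
integrable.

\begin{lemma}\label{lem:decay}
Let $K\ge1$, and let $A$ be Boolean with $\Inf_i(A)\le s^{-9K}$ for every
$i$. Then for $1/K\le t\le1$,
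\[
  J(t)\le C\,(tK)^{-3/2}\,I(A).
\]
\end{lemma}

\begin{proof}
Put $\delta=s^{-9K}$ and
\[
  \lambda=\sqrt{tK}, \qquad k=K/\lambda, \qquad m=\lambda^{10}K .
\]
Then $1\le\lambda\le\sqrt K$ and $1\le k\le K\le m$. By
Theorem~\ref{thm:reduction} and Proposition~\ref{prop:R},
\[
  J(t)\le\Big(3e^{-tk}+2(tm)^{-1/4}+\delta^{1/4}(3\sqrt s)^{k/2}
  +\sqrt\kappa\Big)I(A).
\]
We check that each of the four terms is at most $C\lambda^{-3}$.

For the first two, $tk=\lambda$ and $tm=\lambda^{12}$. For the third,
$s\ge4$ implies $3\sqrt s\le s^2$, and so
\[
  \delta^{1/4}(3\sqrt s)^{k/2}\le s^{-9K/4}s^{K}\le4^{-K}
  \le CK^{-3/2}\le C\lambda^{-3}.
\]
For the fourth, we use $m/k=\lambda^{11}$,
$\lambda^{1/\lambda}\le e^{1/e}$ and $23e^{11/e}<4^6$ to obtain
\[
  \Big(\frac{23s^2m}{k}\Big)^k=\big(23s^2\lambda^{11}\big)^{K/\lambda}
  \le\big(23e^{11/e}s^2\big)^K\le s^{8K}.
\]
Hence $\kappa\le8\lambda^9K^2s^{-K}$, and therefore
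$\lambda^6\kappa\le8K^{19/2}4^{-K}\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=\ln(1/\delta)/(18\ln d)$, so that $\delta=s^{-9K}$. We must show
that $K\Var(A)\le CI(A)$. If $K\le1$, this follows from the Poincar\'e
inequality.

Suppose that $K>1$, and split the integral in~\eqref{eq:variance} at
$t=1/K$ and $t=1$. On the first interval we use $J(t)\le I(A)$, and on the
second we use Lemma~\ref{lem:decay}. On the third, the formula for $J$
gives $J(t)\le e^{-(t-1)}J(1)$, and Lemma~\ref{lem:decay} bounds $J(1)$.
Thus
\[
  \Var(A)\le I(A)\Big(\frac1K+C\int_{1/K}^1(tK)^{-3/2}\,dt+CK^{-3/2}\Big)
  \le\frac{(1+3C)\,I(A)}{K}. \qedhere
\]
\end{proof}

\section{Tribes and the moving qubit}

On diagonal operators, $E_i$ averages over the $i$th coordinate. The
influence of site $i$ is then the expected variance in that coordinate
when the others are fixed, and we can adapt the construction of~\cite{BL}.

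\begin{proof}[Proof of Proposition~\ref{prop:tribes}]
Let $w=\lceil\ln n/\ln d\rceil$ and $r=\lfloor n/w\rfloor$. Since $n\ge6$,
we have $r\ge2$. Choose non-empty sets $S_1,\dots,S_w\subset[d]$ whose
densities have product $p\in[1/(2r),1/r]$. To see that this is possible,
start with singletons, for which $p=d^{-w}\le1/r$, and add elements one at
a time. Each step at most doubles $p$, and the last step reaches $p=1$.

Take $r$ disjoint blocks of $w$ coordinates. Let $A(x)=-1$ if the
restriction of $x$ to some block lies in $S_1\times\dots\times S_w$, and
let $A(x)=1$ otherwise. The probability that $A=1$ is $(1-p)^r$, which
lies in $[1/4,e^{-1/2}]$. Hence $\Var(A)\ge3/4$.

Consider a coordinate whose set $S_j$ has density $\alpha$. It can affect
$A$ only if the other coordinates of its block lie in their sets, which
has probability $p/\alpha$. In that case the variance in this coordinate
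is at most $4\alpha$. Its influence is therefore at most
$4p\le4/r\le8w/n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moving}]
Fix integers $m\ge5$ and $\ell\ge1$. Take $m$ \emph{target} qubits,
indexed by $\Z_m$, with Pauli matrices $X_i$ and $Z_i$. Define a sequence
of operators, indexed by $\Z_{2m}$, by
\[
  P_{2i}=Z_i, \qquad P_{2i+1}=X_iX_{i+1}.
\]
Consecutive members anticommute. Hence, for an integer $r$ and
$0\le\varphi\le1$, the operator
\[
  B(r+\varphi)=\cos(\pi\varphi/2)\,P_r+\sin(\pi\varphi/2)\,P_{r+1}
\]
is Boolean. It has trace zero and degree at most $2$, and
$\|B(\theta)-B(\theta')\|_2\le\frac\pi2|\theta-\theta'|$ for all real
$\theta$ and $\theta'$.

Now add $N=(2m\ell)^2$ \emph{control} qubits. For $z\in\{0,1\}^N$, let
$\Pi_z$ be the projection onto the corresponding basis vector, and let
$|z|$ be the number of ones in $z$. Define
\[
  A=\sum_{z\in\{0,1\}^N}\Pi_z\otimes B(|z|/\ell).
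\]
This operator is Boolean and has trace zero, so $\Var(A)=1$.

Flipping one bit of $z$ changes $|z|/\ell$ by $1/\ell$. Each control qubit
therefore has influence at most $(\pi/(4\ell))^2\le\ell^{-2}$, and these
influences sum to at most $4m^2$.

The influence of a target qubit on $A$ is the average over $z$ of its
influence on $B(|z|/\ell)$. These influences sum to at most $2$, because
$B$ has degree at most $2$. To bound each of them, note that the binomial
distribution of $|z|$ is unimodal and that its largest atom is at most
$N^{-1/2}=1/(2m\ell)$. The difference between the probabilities of two
residue classes modulo $2m\ell$ is an alternating sum of a unimodal
sequence, so it is at most this largest atom. Hence every residue class
has probability at most $1/(m\ell)$, and $\lfloor|z|/\ell\rfloor$ takes
each value modulo $2m$ with probability at most $1/m$. The operator
$B(|z|/\ell)$ acts non-trivially on a given target qubit for at most four
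of these values. So each target qubit has influence at most $4/m$.

Combining the estimates for the two kinds of qubits,
\[
  \sum_i\frac{\Inf_i(A)}{\ln(e/\Inf_i(A))}
  \le\frac{2}{\ln(em/4)}+\frac{4m^2}{\ln(e\ell^2)} .
\]
The right-hand side is at most $\eta$ if we choose first $m$ and then
$\ell$ large enough.
\end{proof}

\end{document}
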